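\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\KK}{\mathbf K}
\newcommand{\oo}{\mathfrak o}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\sD}{\mathsf D}
\newcommand{\E}{\mathsf E}
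\newcommand{\RR}{\mathsf R}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Dhol}{\sD^{\mathrm b}_{\mathrm{hol}}}
\newcommand{\ltens}{\otimes^{\mathsf L}}
\newcommand{\ctens}{\mathbin{\overset{+}{\otimes}}}
\newcommand{\cetens}{\mathbin{\overset{+}{\boxtimes}}}
\newcommand{\rhom}{\RR\mathcal Hom}
\newcommand{\rihom}{\RR\mathcal Ihom}
\newcommand{\cihom}{\mathcal Ihom^+}
\newcommand{\fhom}{\mathcal Hom^{\E}}
\newcommand{\drE}{\mathcal{DR}^{\E}}
\newcommand{\drT}{\mathcal{DR}^{\mathsf T}}
\newcommand{\Dbt}{\mathcal Db^{\mathsf t}}
\newcommand{\Edual}{\mathrm D^{\E}}
\newcommand{\indlim}{\mathop{\text{``$\varinjlim$''}}}
\newcommand{\isoto}{\xrightarrow{\sim}}

\begin{document}

\title[Riemann-Hilbert without resolution of turning points]
{The irregular Riemann-Hilbert correspondence\\
without resolution of turning points}
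\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
D'Agnolo and Kashiwara showed that the enhanced de Rham functor embeds the
derived category of holonomic $\D$-modules into that of $\R$-constructible
enhanced ind-sheaves, with an explicit left inverse. Their proof rests on the
Kedlaya-Mochizuki resolution of turning points and on asymptotic analysis in
several variables.

We give a proof which needs neither. They are replaced by a growth estimate for
flat sections on real subanalytic cubes, which we prove directly. The
correspondence then follows from one K\"unneth formula.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
A regular holonomic $\D$-module is determined by its de Rham complex
\cite{Kas84}. For an irregular one, it is also necessary to record how fast the
solutions grow. D'Agnolo and Kashiwara \cite{DK16} achieved this with the
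enhanced de Rham functor
\[
\drE_X(\M)=(\Omega_X\ltens_{\OO_X}\OO^\E_X)\ltens_{\D_X}\M ,
\]
whose construction combines the ind-sheaves of \cite{KS01} with Tamarkin's extra
real variable. The definitions are recalled in Section~\ref{se:not}. Their main
result reads as follows.

\begin{theorem*}
Let $X$ be a complex manifold of dimension $d_X$.
\begin{enumerate}[\rm(i)]
\item On $\Dhol(\D_X)$, the functor $\drE_X$ is fully faithful, and its values
are $\R$-constructible.
\item Functorially in $\M\in\Dhol(\D_X)$, one has in $\sD^{\mathrm b}(\D_X)$
\[
\M\simeq\fhom\bigl(\Edual\drE_X(\M),\OO^\E_X\bigr)[d_X].
\]
\end{enumerate}
\end{theorem*}

\subsection{}
The original proof, and the later accounts known to us
\cite{KS16b,Kas16,DK24}, reduce the problem to exponential modules. This takes
two deep results. One is the resolution of turning points, conjectured by Sabbah
\cite{Sab00} and proved by Mochizuki \cite{Moc11} and Kedlaya \cite{Ked}. The
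other lifts the resulting formal decomposition to the real blow-up
\cite{Maj84,Sab00,Moc11}. Our purpose is to prove the theorem without either of
them, and to shorten the rest of the argument.

\subsection{}
The functor $\drE_X$ is computed with tempered distributions. So it can be
studied after pulling back by \emph{real} analytic maps, from cubes of any
dimension, and it is insensitive to smooth gauge transformations of moderate
growth. Thus we only have to cover compact sets by finitely many real cubes on
which a fundamental matrix has the form $He^\psi$, with $H^{\pm1}$ tempered and
$\psi$ real, diagonal and subanalytic.

This is Theorem~\ref{th:growth}. It is much weaker than the results it replaces,
as it provides no formal decomposition and no asymptotic expansion. It is also
much easier, because errors of logarithmic size can be ignored. The algebraic
part of its proof takes finitely many gauge transformations, and the analytic
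part is a differential inequality along segments.

\subsection{}
Constructibility follows, and so does a K\"unneth formula in which only one
factor is holonomic. Taking $\D_X$ as the other factor gives (ii), with no appeal
to duality. Full faithfulness comes down to the invertibility of a natural
endomorphism of $\drE_X$. It suffices to check this on modules supported at a
point, where the endomorphism is a nonzero scalar.

In particular we need no real blow-up, no direct image theorem for $\D$-modules,
no computation of tempered holomorphic solutions, and not even the regular
Riemann-Hilbert correspondence.

\subsection{}
The outside results we use are stated in Section~\ref{se:not}. The main ones are
the rectilinearization and preparation of subanalytic functions, the stability of
holonomicity under inverse image, and the inverse image formula for tempered
distributions. From \cite{DK16} we take only the language in which the theorem is
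stated.

Several ideas are borrowed. Working at one valuation at a time, lowering the
dimension or the height, and concluding by compactness is Kedlaya's strategy in
\cite{Ked}. Lemma~\ref{le:lattice} adapts the lattices of G\'erard and Levelt
\cite{GL73}, Lemma~\ref{le:split} is a finite order form of the classical
splitting lemma (see \cite{Was65}), and \S\ref{ss:flat} is a dichotomy argument
in the tradition of Levinson \cite{Lev48}. The contents of
\S\S\ref{ss:stable}--\ref{ss:ext} and \ref{ss:drT}--\ref{ss:prod} are essentially
in \cite{DK16}, and are proved again here. The idea of applying the K\"unneth
formula to the evaluation morphism also comes from there. A formula close to
\eqref{eq:kernel} was derived from \cite{DK16} by Kashiwara and Schapira
\cite{KS16a}.

\subsection{}
Section~\ref{se:growth} proves the growth estimate. Sections~\ref{se:constr}
and~\ref{se:temp} treat constructible objects and enhanced distributions. The
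theorem is proved in Section~\ref{se:RH}.

\section{Notations and background}\label{se:not}

\subsection{Subanalytic germs}
We say \emph{definable} for globally subanalytic, and use freely analytic cell
decomposition and definable choice (see \cite{DM96}).

Let $\pp$ be an ultrafilter of definable subsets of a Euclidean space, and let $d$
be the least dimension of its members. The germs along $\pp$ of definable complex
valued functions form a field $\KK$. Each germ is analytic on a member which is
a cell of dimension $d$, so that forms and vector fields over $\KK$ make sense.
A \emph{coordinate system} is a $d$-tuple $x$ of real germs with
$dx_1\wedge\dots\wedge dx_d\ne0$. It identifies a member of $\pp$ with an open
subset of $\R^d$. Given such a system, we write $\xi_i=x_i\partial_{x_i}$.

For functions $u,v$, definable or not, write $u\preceq v$ if $|u|\le C|v|$ on
some member of $\pp$ for some $C>0$, and $u\prec v$ if this is so for every
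$C>0$. Write $u\asymp v$ if $u\preceq v\preceq u$. Then
$\oo=\{f\in\KK\,;\,f\preceq1\}$ is a valuation ring with maximal ideal
$\mm=\{f\,;\,f\prec1\}$, and the limit along $\pp$ identifies $\oo/\mm$ with
$\C$. A matrix is said to lie in a subset of $\KK$ if its entries do.

Set $Q=\left]0,1\right[^d$. Call a real function on $Q$ \emph{monomial} if it is
zero or of the form $z^mw(z)$, with $m\in\Z^d$ and $w$ analytic and nowhere zero
near $\overline Q$. We need two classical theorems.

\begin{enumerate}
\item[(R)] \emph{Rectilinearization.} Given $S\in\pp$ and finitely many definable
real functions $f_j$ on $S$, there are a map $\gamma\colon Q\to S$ and a
coordinate system $z$ with $0<z_i\prec1$ and $\gamma\circ z=\id$, such that the
$f_j\circ\gamma$ and the components of $\gamma$ are monomial.
\end{enumerate}
To obtain this form, apply \cite[Theorems 0.1, 0.2 and 4.4]{BM88} to the graph of
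$(f_j)$ in a product of projective lines, lift $\pp$ by definable choice, and put
the origin at its limit (see also \cite{Par94}). We call $\gamma$ a \emph{chart}
at $\pp$. One has $\gamma(Q)\in\pp$. One may \emph{shrink} a chart, replacing
$\gamma(z)$ by $\gamma(cz)$ with $0<c<1$.

\begin{enumerate}
\item[(P)] \emph{Preparation} (\cite{LR97}, see \cite[\S\S2--3]{CM11}). Given a
coordinate system and finitely many nonzero real germs $f$, after a definable
change of coordinates $x_i\mapsto x_i-a_i(x_1,\dots,x_{i-1})$ each $f$ has the
form $|x|^qU(|x|^{q_1},\dots,|x|^{q_r})$. Here the exponents are in
$\mathbb Q^d$, the arguments of $U$ are bounded, and $U$ is analytic and nonzero
at their limit.
\end{enumerate}
We then say that $f$ is \emph{prepared}. All we use is that
$\xi^\alpha f\preceq f$ for every multi-index $\alpha$, and that the change of
coordinates does not affect $\partial_{x_d}$.

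\subsection{Ind-sheaves}
We use the six operations on ind-sheaves and the functor $\alpha$ from
ind-sheaves to sheaves \cite{KS01}. A bordered space is a pair $(U,M)$ with $U$
open in $M$. Its category is the bounded derived category of ind-sheaves on $M$,
modulo that of $M\setminus U$. The operations for bordered spaces are those of
\cite{KS01}, performed on the closure of the graph of a map, and they obey the
usual adjunction, base change and projection formulas. The words \emph{over $U$}
will mean after restriction to $(U,M)$, times any other factors present.

Let $\Lambda$ be a composition of functors $f^{-1}$, $f^!$, $\RR f_{!!}$,
$K\otimes\ast$ and $\rihom(F,\ast)$, where $F$ is a complex of ordinary sheaves.
We recall the following from \cite[Ch.~5]{KS01} and \cite[\S15.4]{KS06}.
\begin{enumerate}
\item[(I)] The functors $H^k\Lambda$, and $\Hom(F,\Lambda(\ast))$ for $F$ with
compact support, commute with filtrant ind-limits of sheaves. The functors
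$\Lambda$ and $\alpha$ commute with tensoring over $\D$ by a complex of
$\D$-modules.
\end{enumerate}
Thus a morphism between two such functors is invertible if it is so on sheaves.
For example, let $M,N$ be real analytic manifolds, as they will be throughout,
with projections $p_1,p_2$ from $M\times N$. For $F$ an $\R$-constructible complex
on $M$ with Verdier dual $\mathrm DF$, the isomorphism
\begin{equation}\label{eq:KS}
F\boxtimes L\isoto\rihom(p_1^{-1}\mathrm DF,p_2^!L)
\end{equation}
of \cite[Proposition 3.4.4]{KS90} holds for complexes $L$ of ind-sheaves on $N$.

\subsection{Enhanced ind-sheaves}
Let $\mathsf P$ be the real projective line and $\R_\infty=(\R,\mathsf P)$, with
coordinate $t$. Denote by $\sD(M)$ the category attached to $M\times\R_\infty$,
and by $\pi$ the projection to $M$. The category $\E(M)$ of enhanced ind-sheaves
is the quotient of $\sD(M)$ by the objects $\pi^{-1}L$. We omit $\pi^{-1}$ and
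identity factors of maps from the notations when no confusion can arise.

The cone $\RR^\E K$ of $\pi^{-1}\RR\pi_*K\to K$ is the representative of $K$
killed by $\RR\pi_*$. In particular, vanishing in $\E(M)$ is local on $M$. By
adjunction, morphisms in $\sD(M)$ and in $\E(M)$ agree if the target is killed by
$\RR\pi_*$, or the source by $\RR\pi_{!!}$.

Let $q_1,q_2,\mu$ be the maps $(t_1,t_2)\mapsto t_1,\ t_2,\ t_1+t_2$, let
$a(t)=-t$, and let $\delta$ be the diagonal embedding of $M$. One sets
\begin{gather*}
K\cetens L=\RR\mu_{!!}(K\boxtimes L),\qquad K\ctens L=\delta^{-1}(K\cetens L),\\
\cihom(K,L)=\RR\mu_*\rihom(q_1^{-1}a^{-1}K,q_2^!L),\\
\fhom(K,L)=\alpha\RR\pi_*\rihom(K,\RR^\E L).
\end{gather*}
Then $\ctens$ is a tensor product with unit $\C_{\{t=0\}}$ and inner hom
$\cihom$. One has $\Hom_{\E(M)}(K,L)=H^0(M;\fhom(K,L))$. If $i_0$ is the embedding
of $\{t=0\}$, adjunction gives
\begin{equation}\label{eq:fhom}
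\fhom(K,L)\simeq\alpha\, i_0^!\,\RR^\E\cihom(K,L).
\end{equation}

Write $\C_{\{t<*\}}=\indlim_{c\to+\infty}\C_{\{t<c\}}$. In $\E(M)$ one sets
\[
\C^\E=\indlim_{c\to+\infty}\C_{\{t\ge c\}}\simeq\C_{\{t<*\}}[1],\quad
\omega^\E_M=\omega_M\otimes\C^\E,\quad \Edual K=\cihom(K,\omega^\E_M).
\]
A \emph{constructible complex} will mean a complex $F$ of sheaves on $M\times\R$
whose extension by zero to $M\times\mathsf P$ is $\R$-constructible. An object
$K\in\E(M)$ is \emph{$\R$-constructible} if, for each relatively compact
subanalytic open set $U$, one has $\C_U\otimes K\simeq\C^\E\ctens F$ for such an
$F$.

\subsection{$\D$-modules and tempered distributions}
Let $\A_M$ and $\D_M$ be the restrictions to $M$ of the sheaves $\OO$ and $\D$ of
a complexification. For $\D$-modules, $f^*$ is the derived $\OO$-module inverse
image and $\boxtimes$ the exterior product. The functor $f^*$ preserves
holonomicity. For this and other basic facts see \cite{Kas03}.

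The sections of the ind-sheaf $\Dbt_M$ on a subanalytic open set $U$ are the
distributions which extend to $M$. It has no higher cohomology on such sets, and
$\alpha\Dbt_M$ is the sheaf of distributions \cite[\S7.2]{KS01}. A smooth function
on $U$ is \emph{tempered} if each derivative is locally bounded by a power of the
distance to $\partial U$. Extendable distributions are dual to test functions
which are flat on $M\setminus U$. Hence, over $U$, they are preserved by tempered
multipliers, and by subanalytic changes of variables which are tempered together
with their inverses. Denote by $\vee$ the twist by densities.

\begin{enumerate}
\item[(T)] For $f\colon M'\to M$ real analytic, integration along the fibers
induces by adjunction an isomorphism
$(\Dbt_{M'})^\vee\ltens_{\D_{M'}}\D_{M'\to M}\isoto f^!(\Dbt_M)^\vee$ of right
$f^{-1}\D_M$-modules.
\end{enumerate}
See \cite[\S4]{KS96}, or \cite[\S A.3]{Pre13} for this formulation. For a
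projection $f$, it implies that $f^{-1}\Dbt_M$ is resolved by the relative de
Rham complex of $\Dbt_{M'}$.

Finally, for $X$ a complex manifold, $\OO^{\mathsf t}_X$ is the Dolbeault complex
of $\Dbt_X$, and
\[
\OO^\E_X=i^!\rhom_{\D_{\mathbb P}}
(\mathcal E^\tau,\OO^{\mathsf t}_{X\times\mathbb P})[2].
\]
Here $\mathbb P$ is the complex projective line, $\mathcal E^\tau$ is the
meromorphic connection generated by $e^\tau$, and
$i\colon X\times\R_\infty\to X\times\mathbb P$ is the embedding.

\section{Growth of flat sections}\label{se:growth}

In this section we prove the estimate which replaces the resolution of turning
points. Until \S\ref{ss:cubes}, an ultrafilter $\pp$ of dimension $d$ is fixed.

\subsection{Normal connections}
An $n\times n$ matrix $A$ of $1$-forms defines a connection $d+A$, with curvature
$\Theta_A=dA+A\wedge A$. A gauge transformation $G$ changes these to
$A^G=G^{-1}AG+G^{-1}dG$ and $G^{-1}\Theta_AG$.

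\begin{definition}
A flat connection on $Q$ is \emph{normal} if its matrix is meromorphic near
$\overline Q$ with poles on $\{z_1\cdots z_d=0\}$, and if it has a fundamental
matrix $He^\psi$, where $H^{\pm1}$ are tempered on $Q$ and $\psi$ is diagonal with
real monomial entries $\psi_j$.
\end{definition}

\begin{theorem}\label{th:growth}
Given finitely many flat connections over $\KK$, the chart in {\rm(R)} can be
chosen so that their pull-backs to $Q$ are normal.
\end{theorem}

We first diagonalize the connection up to logarithmic terms. A \emph{logarithmic
metric} is a finite sum $\ell=\sum|df_j/f_j|$, with $f_j$ nonzero real germs. For
a $q$-form $\omega$, definable or not, write $\omega=O(\rho)$ if for some $\ell$
and $C$
\[
|\omega(v_1,\dots,v_q)|\le C|\rho|\,\ell(v_1)\cdots\ell(v_q)
\]
for all tangent vectors at all points of some member of $\pp$. Note that
$df=O(f)$ for every $f\in\KK$. If the $f_j$ are prepared, then
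$\ell(\xi_i)\preceq1$. If they are monomial in a chart $\gamma$, then
$\gamma^*\ell\le C\sum|dz_i/z_i|$ on the whole of $Q$.

For a positive germ $\rho\succeq1$, consider the valuation ring
\[
\oo_\rho=\{f\in\KK\,;\,f^j\preceq\rho\text{ for all }j\ge1\}\supset\oo .
\]
The \emph{height} $h(\rho)$ is the greatest length of a chain
$\rho=\rho_1,\dots,\rho_h$ of positive unbounded germs with
$\rho_{i+1}\in\oo_{\rho_i}$. It is zero if $\rho$ is bounded. The $\rho_i$ are
independent in $\KK^\times/\oo^\times$, and by (R) they lie in a subgroup with $d$
generators. Hence $h(\rho)\le d$.

The next statement allows a small curvature, so that it can be proved by
induction.

\begin{proposition}\label{pr:diag}
For each $\nu\ge1$ there is an integer $k=k_\nu\ge1$ with the following property.
Let $A$ be an $n\times n$ matrix of $1$-forms over $\KK$ with
\[
A=O(\rho),\qquad \Theta_A=O(\rho^{-k}),\qquad n+d+h(\rho)\le\nu .
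\]
Then there are a diagonal matrix $\varphi$ over $\KK$ and a smooth invertible
matrix $G$ on a member of $\pp$, not necessarily definable, such that
\[
G^{\pm1}\preceq\rho^k,\qquad A^G=d\varphi+O(1).
\]
\end{proposition}

Its proof requires four lemmas.

\subsection{Lattices and splittings}

\begin{lemma}\label{le:closed}
If $\lambda$ is a $1$-form over $\KK$ with $d\lambda=O(1)$, then
$\lambda=d\varphi+O(1)$ for some $\varphi\in\KK$.
\end{lemma}

\begin{proof}
In a suitable chart, $\lambda=\sum_mz^m\lambda_m$ is a convergent Laurent series
with poles of finite order, the $\lambda_m$ being constant combinations of the
$dz_i/z_i$. Set $\omega_m=\sum m_i\,dz_i/z_i$. We may assume that
$d\lambda=\sum z^m\omega_m\wedge\lambda_m$ has bounded coefficients on $Q$ in the
logarithmic basis. Then, for $m\notin\Z_{\ge0}^d$, one has
$\omega_m\wedge\lambda_m=0$, so $\lambda_m=c_m\omega_m$ with
$|c_m|\le|\lambda_m|$. Take $\varphi=\sum_{m\notin\Z_{\ge0}^d}c_mz^m$.
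\end{proof}

For vector fields $\eta_1,\dots,\eta_r$ over $\KK$, denote by
$I(\eta_1,\dots,\eta_r)\subset\KK$ the $\oo$-module generated by all the
$\eta_if/f$ with $f\in\KK^\times$. Real germs $f$ suffice to generate it.

\begin{lemma}\label{le:coord}
There is a coordinate system in which one of the following holds:
\begin{enumerate}[\rm(a)]
\item $I(\xi_1,\dots,\xi_d)\subset\oo_\rho$,
\item the $\oo_\rho$-module $\oo_\rho I(\partial_{x_d})$ is not principal.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose coordinates for which $I(\xi_i)\subset\oo_\rho$ for as many indices $i$ as
possible. If (a) fails, we may suppose that $d$ is not such an index. If (b)
fails too, then $\oo_\rho I(\partial_{x_d})$ is generated by some
$\partial_{x_d}f/f$ with $f$ real. Replace $x_d$ by $f$. The new vector fields are
$\xi'_d=(f/\partial_{x_d}f)\,\partial_{x_d}$ and
$\xi'_i=\xi_i-(\xi_if/f)\,\xi'_d$ for $i<d$. The inclusion still holds for the
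previous indices, and now also for $d$. This is a contradiction.
\end{proof}

\begin{lemma}\label{le:lattice}
Let $\eta_1,\dots,\eta_r$ be nonzero commuting real vector fields, and set
$I=I(\eta_1,\dots,\eta_r)$. Let $A$ be traceless, with $A=O(\rho)$ and
$\Theta_A=O(\rho^{-n})$. Then there are $G\in\GL_n(\KK)$ with
$G^{\pm1}\preceq\rho^{n-1}$ and a positive germ $\sigma$, such that all the
$A^G(\eta_i)$ lie in $\sigma\oo+I$. Moreover, if $\sigma\notin I$, the limit of
$\sigma^{-1}A^G(\eta_i)$ has at least two distinct eigenvalues for some $i$.
\end{lemma}

\begin{proof}
(i) Set $\nabla_i=\eta_i+A(\eta_i)$. For a word $w$ in $1,\dots,r$ of length
$|w|$, let $\nabla_w$ be the corresponding product. Let $e$ run through the
standard basis of $\KK^n$. Since $A(\eta_i)$ lies in $\rho I$ and
$\eta_if\in fI$ for all $f$, there is a positive $\beta\in I$ with
$\nabla_we\preceq(\rho\beta)^{|w|}$ for $|w|\le n$. For $\sigma\succeq\beta$, let
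$L_\sigma$ be the $\oo$-module generated by the vectors
$e_w=\sigma^{-|w|}\nabla_we$ with $|w|<n$. Then
\[
\oo^n\subset L_\sigma\subset\rho^{n-1}\oo^n .
\]
Call $\sigma$ \emph{admissible} if $L_\sigma$ also contains the $e_w$ with
$|w|=n$. For example, $\rho\beta$ is admissible.

Admissibility means that each $n\times n$ minor of the larger family of vectors
is $\preceq$ some minor of the smaller one. Each minor has the form
$c\sigma^{-j}$, with $c\in\KK$ independent of $\sigma$. So the admissible $\sigma$
form a finite union of closed intervals in the divisible ordered group
$\KK^\times/\oo^\times$. Take the least one.

As $\oo$ is a valuation ring, $L_\sigma$ has a basis among its generators. Let $G$
have this basis as columns. The formula
\begin{equation}\label{eq:word}
\nabla_ie_w=\sigma e_{iw}-|w|(\eta_i\sigma/\sigma)e_w
\end{equation}
shows that $A_i:=A^G(\eta_i)$ lies in $\sigma\oo+I$.

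\smallskip\noindent(ii)
Assume $\sigma\notin I$, so that $I\subset\sigma\mm$. Then $\sigma^{-1}\nabla_i$
induces an endomorphism $B_i$ of $L_\sigma/\mm L_\sigma$, whose matrix is
$\lim\sigma^{-1}A_i$. It is traceless, because
$\operatorname{tr}A_i=\eta_i(\det G)/\det G\in I$. The $B_i$ commute, because
\[
[A_i,A_j]=G^{-1}\Theta_A(\eta_i,\eta_j)G-\eta_iA_j+\eta_jA_i\prec\sigma^2 .
\]
Suppose that each $B_i$ has a single eigenvalue. Then they are nilpotent, and any
product of $n$ of them vanishes. By \eqref{eq:word}, $e_w\in\mm L_\sigma$ for
$|w|=n$. Choose a positive $\varepsilon\in\mm$ such that
$\varepsilon\sigma\succeq\beta$ and these vectors lie in $\varepsilon^nL_\sigma$.
Since $L_\sigma\subset L_{\varepsilon\sigma}$, the germ $\varepsilon\sigma$ is
admissible, contrary to the choice of $\sigma$.
\end{proof}

Given a coordinate system, consider the ring
\[
R=\{f\in\KK\,;\,\xi^\alpha f\in\oo_\rho\text{ for all }\alpha\in\Z_{\ge0}^d\}.
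\]
It is stable under the $\xi_i$. By the chain rule, it contains $U(f_1,\dots,f_r)$
whenever $f_j\in R\cap\oo$ and $U$ is holomorphic at the limit of
$(f_1,\dots,f_r)$.

\begin{lemma}\label{le:split}
Let $l\ge0$. Assume that the $A(\xi_i)$ lie in $\rho\,\oo_\rho$, that the
$\Theta_A(\xi_i,\xi_j)$ lie in $\rho^{-l}\oo_\rho$, and that
$A(\xi_d)=\sigma B$, where
\begin{enumerate}[\rm(1)]
\item $\sigma\notin\oo_\rho I(\xi_d)$, and $\xi_i\sigma/\sigma\in R$ for all $i$,
\item $B$ lies in $R\cap\oo$, and $\lim B$ has at least two distinct eigenvalues.
\end{enumerate}
Then there are $G\in\GL_n(\oo)$ and a nontrivial block decomposition such that the
lower left block of $A^G$ is $O(\rho^{-l})$.
\end{lemma}

\begin{proof}
Set $\zeta=\sigma^{-1}\xi_d$. Since $1\in I(\xi_d)$, it follows from (1) that
$\sigma^{-1}\oo_\rho\subset\mm$ and that some power of $\sigma$ exceeds $\rho$.
It also follows that $\sigma^{-1}\in R$, that
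$\zeta(\sigma^{-j}R)\subset\sigma^{-j-1}R$, and that $\zeta f\prec f$ for all
$f\in\KK$.

After a constant gauge transformation, $\lim B$ is block diagonal, with two blocks
having disjoint spectra. So the operator $P\mapsto B_{22}P-PB_{11}$ is invertible
over $\oo$. For $G=\left(\begin{smallmatrix}1&0\\P&1\end{smallmatrix}\right)$, the
lower left block of $A^G(\zeta)$ is $\zeta P+W(P)$, where
\[
W(P)=B_{21}+B_{22}P-PB_{11}-PB_{12}P .
\]
By the implicit function theorem, for $Y$ in $\mm$ the equation $W(P)=-Y$ has a
solution $P=U(B,Y)$ in $\mm$, with $U$ holomorphic at $(\lim B,0)$. Set $P_0=0$
and $P_{j+1}=U(B,\zeta P_j)$. These matrices lie in $R\cap\mm$. The entries of
$P_{j+1}-P_j$ are $R$-linear combinations of those of $\zeta(P_j-P_{j-1})$, so by
induction they lie in $\sigma^{-j}R$. Hence so do those of
$\zeta P_j+W(P_j)=\zeta(P_j-P_{j-1})$.

Take $P=P_j$ with $j$ large, and replace $A$ by $A^G$. The bounds on $A$ and
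$\Theta_A$ and the limit of $B$ are unchanged, and now $B_{21}$ lies in
$\sigma^{-j}R$. Let $C_i$ be the lower left block of $A(\xi_i)$. The same block of
the identity
\[
\Theta_A(\xi_d,\xi_i)=\xi_dA(\xi_i)-\xi_i(\sigma B)+[\sigma B,A(\xi_i)]
\]
shows that $\zeta C_i+B_{22}C_i-C_iB_{11}$ lies in
$\sigma^{-1}\rho^{-l}\oo_\rho+\sigma^{-j}\rho\,\oo_\rho\subset\rho^{-l}\oo$.
Since $\zeta C_i\prec C_i$, we get $C_i\preceq\rho^{-l}$.
\end{proof}

\subsection{Diagonalization}

\begin{proof}[Proof of Proposition~\ref{pr:diag}]
If $h(\rho)=0$, take $G=1$ and $\varphi=0$. This covers $\nu=1$, with $k_1=1$.
Assume $h(\rho)>0$ and argue by induction, with
\[
k'=k_{\nu-1},\qquad l=4k'+1,\qquad k_\nu=\nu(l+1).
\]
Since $d\operatorname{tr}A=\operatorname{tr}\Theta_A=O(1)$,
Lemma~\ref{le:closed} allows us to subtract the scalar form
$\operatorname{tr}A/n$. So we may assume $A$ traceless.

Take coordinates as in Lemma~\ref{le:coord}. Apply Lemma~\ref{le:lattice} to
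$\xi_1,\dots,\xi_d$ in case (a), and to $\partial_{x_d}$ in case (b). This gives
$I$, $\sigma$ and $G$. Replace $A$ by $A^G$ and $\rho$ by $\rho^n$, which changes
neither $\oo_\rho$ nor the height. Now
\[
A=O(\rho),\qquad\Theta_A=O(\rho^{-l})
\]
for some metric $\ell=\sum|df_j/f_j|$, and it suffices to reach the conclusion by
a further gauge transformation with $G^{\pm1}\preceq\rho^l$.

In case (a) one has $\oo_\rho I=\oo_\rho$. In case (b) one has $\oo_\rho I=I$.
Indeed, for each nonzero $b\in I$ there is then $b'\in I$ with
$b'/b\notin\oo_\rho$, so that $\oo_\rho b\subset\oo b'$. There are three
possibilities.

\smallskip\noindent(i)
\emph{Case {\rm(a)} with $\sigma\in\oo_\rho I$: the height drops.}
Here $A=O(\theta)$ for some positive $\theta\in\oo_\rho$ with $\theta\succeq1$.
Since $h(\theta)<h(\rho)$ and $\theta^{k'}\preceq\rho$, the induction hypothesis
for $\theta$ gives the result.

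\smallskip\noindent(ii)
\emph{Case {\rm(b)} with $\sigma\in\oo_\rho I$: the dimension drops.}
Write $x=(x',y)$. We have $A(\partial_y)\preceq\partial_yg/g$ for a real germ $g$.
Prepare $g$, $\rho$ and the $f_j$. Then on some open cell
$S=\{x'\in S',\ b_-(x')<y<b_+(x')\}$ belonging to $\pp$ and avoiding the
coordinate hyperplanes, all data are analytic and
\begin{equation}\label{eq:cell}
|A(\xi_d)|\le C,\quad|\xi_d\rho|\le C\rho,\quad|A(\xi_i)|\le C\rho,\quad
|\Theta_A(\xi_i,\xi_j)|\le C\rho^{-l}.
\end{equation}
By (P), $I$ is generated by the germs $1/(y-s(x'))$ with $s$ definable. As $I$ is
not principal, there is an $s$ such that $y-s\prec y$ and $y-s\prec y-b_\pm$
(infinite walls being ignored). Thus, for $x$ in a member of $\pp$, the segment
from $(x',s(x'))$ to $x$ lies in $S$, and $1/2<y/s<2$.

Let $A'$ and $\rho'$ be the pull-backs of $A$ and $\rho$ by
$x'\mapsto(x',s(x'))$. They are defined at the projection of $\pp$ to $\R^{d-1}$.
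By \eqref{eq:cell}, the ratios $(\rho/\rho')^{\pm1}$ are uniformly bounded on the
segments. In particular $h(\rho')\le h(\rho)$. Moreover $A'=O(\rho')$ and
$\Theta_{A'}=O(\rho'^{-l})$ for the metric $|ds/s|+\sum_{i<d}|dx_i/x_i|$. By
induction there is $G'$ with $G'^{\pm1}\preceq\rho^{k'}$ and
$A'^{G'}=d\varphi+O(1)$.

Let $G$ solve $\partial_yG=-A(\partial_y)G$, with $G=1$ on $\{y=s\}$. By
\eqref{eq:cell}, $G^{\pm1}$ are bounded on the segments. The form $A^G$ has no
$dy$ component, restricts to $A'$ on $\{y=s\}$, and satisfies
\[
\xi_d\,A^G(\xi_i)=G^{-1}\Theta_A(\xi_d,\xi_i)G .
\]
Integration along the segments gives $A^G=A'+O(\rho^{-l})$. As $l\ge2k'$, we
obtain $A^{GG'}=d\varphi+O(1)$.

\smallskip\noindent(iii)
\emph{If $\sigma\notin\oo_\rho I$, the rank drops.}
In case (a) we have $R=\oo_\rho$, and Lemma~\ref{le:split} applies after
renumbering the coordinates. In case (b), prepare $\sigma$, the $f_j$, and the
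real and imaginary parts of the entries of $B=\sigma^{-1}A(\partial_{x_d})$. Then
Lemma~\ref{le:split} applies with $x_d\sigma$ in place of $\sigma$. A gauge
transformation in $\GL_n(\oo)$ preserves our bounds, so we may assume
$A_{21}=O(\rho^{-l})$.

The curvatures of the diagonal blocks $A_{11}$ and $A_{22}$ differ from the
corresponding blocks of $\Theta_A$ by $A_{12}\wedge A_{21}$ and
$A_{21}\wedge A_{12}$. Hence they are $O(\rho^{1-l})$. The induction hypothesis
provides $G_1,G_2$ for these blocks, with $G_i^{\pm1}\preceq\rho^{k'}$. Take
\[
G=\operatorname{diag}(G_1,\rho^{-2k'-1}G_2).
\]
Both off-diagonal blocks of $A^G$ are $O(1)$, since $l=4k'+1$. The scalar factor
only adds a multiple of $d\rho/\rho=O(1)$ to the diagonal.
\end{proof}

\subsection{Flat sections on a cube}\label{ss:flat}

\begin{proof}[Proof of Theorem~\ref{th:growth}]
We treat one flat connection $A$. We will only ask that the chart be small and
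satisfy (R) for certain data, so one chart will serve for several connections.

Choose $\rho$ with $A=O(\rho)$, and take $G$ and $\varphi$ from
Proposition~\ref{pr:diag}. Set $\psi_j=-\operatorname{Re}\varphi_j$. Adding a
bounded germ to $\varphi_j$ changes $d\varphi_j$ by $O(1)$. So we may assume that
$\psi_1\le\dots\le\psi_n$, and that each difference is zero or unbounded. Take a
chart on which the bounds of the proposition hold, the \emph{gaps}
$\psi_j-\psi_i\neq0$ $(i<j)$ are $\ge1$, and all the data, including the gaps, are
monomial. Then each gap has the form
\[
g=z^{-m}w(z),\qquad m\in\Z_{\ge0}^d\setminus\{0\},\quad w>0\text{ on }\overline Q .
\]
After shrinking, everything is defined on $\left]0,1\right]^d$. We use the
coordinates $s_i=-\log z_i$, and denote by a dot the derivative along a path. A
flat section $u$ of $d+A^G$ satisfies
\begin{equation}\label{eq:ode}
|\dot u_j+\dot\varphi_ju_j|\le C\,|\dot s|\,|u|.
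\end{equation}
Fix $r$ with $\psi_r<\psi_{r+1}$ or $r=n$, and write $u=(u',u'')$ with
$u'\in\C^r$.

\smallskip\noindent(i)
\emph{There is an $r$-dimensional space $L_r$ of flat sections with
$|u''|\le|u'|$ everywhere.}
We may assume $r<n$. If $\dot s\in[1,2]^d$, then
$\dot g=z^{-m}(\langle m,\dot s\rangle w+\dot w)$ tends uniformly to $+\infty$ as
$z\to0$. Shrink the chart accordingly. Then, along such a path, \eqref{eq:ode}
shows that $\log(|u''|/|u'|)$ has positive derivative wherever $|u''|=|u'|\ne0$.
Hence the inequality $|u''|>|u'|$, once true, persists along the path.

Let $L_r^c$ be the $r$-dimensional space of flat sections with $u''=0$ at
$s=(c,\dots,c)$. Any given point is joined to this one by a segment as above, if
$c$ is large. So $|u''|\le|u'|$ at the given point for $u\in L_r^c$. Take for $L_r$
a limit point of the $L_r^c$ in the Grassmannian, as $c\to\infty$.

\smallskip\noindent(ii)
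\emph{Each $u\in L_r$ satisfies $|u|\le Ce^{\psi_r}(z_1\cdots z_d)^{-C}$ for some
$C$.}
Let $u\ne0$, and follow the path $\tau\mapsto\tau s$ for $0\le\tau\le1$. By
\eqref{eq:ode} and (i),
\[
\frac d{d\tau}\bigl(\log|u'|-\psi_r\bigr)
\le\max_{i\le r}(\dot\psi_i-\dot\psi_r)+C|s| .
\]
It is thus enough to bound $\int_0^1\max(0,-\dot g)\,d\tau$ uniformly in $s$, for
each gap $g$. We have
\[
\dot g=e^{\tau\langle m,s\rangle}(\langle m,s\rangle w+\dot w),\qquad
|\dot w|\le C\sum s_ie^{-\tau s_i}.
\]
So $\tau|\dot w|$ and $\int_0^1|\dot w|\,d\tau$ are bounded. Where $\dot g<0$, the
exponent $\tau\langle m,s\rangle\le\tau|\dot w|/w$ is bounded, and therefore
$-\dot g\le C'|\dot w|$. This gives the required bound.

\smallskip\noindent(iii)
For each $j$, let $r(j)\ge j$ be the last index with $\psi_{r(j)}=\psi_j$. Choose
successively independent sections $u^j\in L_{r(j)}$, and let $H_0$ have columns
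$e^{-\psi_j}u^j$. By (ii), $H_0$ is bounded by a multiple of a power of
$z_1\cdots z_d$. So is $1/\det H_0$, because
\[
d\log|\det H_0|=-\operatorname{Re}\operatorname{tr}(A^G-d\varphi)
\]
is bounded in the coordinates $s$. Hence $H=GH_0$ and $H^{-1}$ have such bounds,
and $He^\psi$ is a fundamental matrix for $A$. The equation $dH=-AH-H\,d\psi$ has
meromorphic coefficients, and yields such bounds for all derivatives.
\end{proof}

\subsection{Adapted cubes}\label{ss:cubes}
A \emph{cube} in $M$ is an analytic map $f$ to $M$ from a neighborhood of
$\overline Q=[0,1]^d$, for some $d\ge0$. It is \emph{adapted} to
$\M\in\Dhol(\D_M)$ if each cohomology module of $(f^*\M)[1/(z_1\cdots z_d)]$ is a
free $\A[1/(z_1\cdots z_d)]$-module of finite rank with a normal connection.

\begin{corollary}\label{co:cubes}
For $\M\in\Dhol(\D_M)$, any compact subset of $M$ is covered by the images $f(Q)$
of finitely many adapted cubes.
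\end{corollary}

\begin{proof}
It suffices to treat a closed coordinate ball. If there were no finite cover, some
ultrafilter $\pp$ of definable subsets of the ball would contain the complements
of all these images. Take a chart $\gamma_0$ at $\pp$, with coordinates $z$. Being
bounded and monomial, $\gamma_0$ is analytic near $\overline Q$.

The complex $\gamma_0^*\M$ is holonomic. So, near $0$ in $\C^d$, its
characteristic variety lies in the zero section outside some hypersurface
$\{g=0\}$. The graded pieces of high degree of a good filtration on a cohomology
module are then $g$-torsion, so the module becomes finitely generated over
$\A[1/g]$ after inverting $g$. Replacing $g$ by a nonzero multiple, we may assume
that $g$ is real and that these modules are free. Their connection matrices are
definable on $S=\left]0,c\right[^d\cap\{g\ne0\}$ for small $c$, and $S$ belongs to
$z(\pp)$.

Theorem~\ref{th:growth} gives a chart $\gamma_1\colon Q\to S$ at $z(\pp)$ which
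makes these connections normal and $g$ monomial. By freeness, $\gamma_1^*$
commutes with taking their cohomology. So $f=\gamma_0\gamma_1$ is adapted, and
$f(Q)\in\pp$, a contradiction.
\end{proof}

\section{Constructible enhanced ind-sheaves}\label{se:constr}

We prove here the few properties of $\E(M)$ that we need.

\subsection{Stable objects}\label{ss:stable}
The fundamental class of $0\in\R$ gives a morphism
\[
\iota\colon\C_{\{t=0\}}\to\C_{\{|t|<1\}}[1]\to\C_{\{t<*\}}[1]=\C^\E .
\]
Call $L\in\E(M)$ \emph{stable} if $\iota\ctens L$ is invertible. One has
$\C_{\{t<b\}}[1]\ctens\C_{\{t<c\}}[1]\simeq\C_{\{t<b+c\}}[1]$, and under this
identification $\iota$ induces the inclusions. Passing to the limit, $\C^\E$ is
stable. Thus $\C^\E\ctens\ast$ is a projector \cite[\S4.1]{KS06}, and for $L$ stable
\begin{equation}\label{eq:stable}
\Hom(\C^\E\ctens K,L)\simeq\Hom(K,L).
\end{equation}
By adjunction, the same holds with $\cihom$ in place of $\Hom$.

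\begin{lemma}\label{le:cone}
The objects $\C^\E\ctens F$, for $F$ a constructible complex supported above a
compact subset of $M$, form a full triangulated subcategory of $\E(M)$.
\end{lemma}

\begin{proof}
Consider $v\colon\C^\E\ctens F\to\C^\E\ctens F'$. Replacing $F$ by
$\C_{\{t\ge0\}}\ctens F$, we may assume $\RR\pi_{!!}F=0$. The restriction of $v$ to
$F$ is then a morphism in $\sD(M)$. By (I), it comes from a morphism of complexes
of sheaves $v'\colon F\to\C_{\{t<c\}}[1]\ctens F'$. By \eqref{eq:stable}, $v$ is
isomorphic to $\C^\E\ctens v'$, so its cone has the required form.
\end{proof}

\subsection{Exterior products}\label{ss:ext}
For a constructible complex $F$, set $F^*=a^{-1}\mathrm DF$.

\begin{proposition}\label{pr:ext}
Let $F$ be a constructible complex on $M\times\R$, and $L\in\E(N)$. Then the
natural morphism
\[
F\cetens L\to\cihom(p_1^{-1}F^*,p_2^!L)
\]
is an isomorphism in $\E(M\times N)$.
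\end{proposition}

\begin{proof}
By \eqref{eq:KS}, this is the morphism
$\RR\mu_{!!}(F\boxtimes L)\to\RR\mu_*(F\boxtimes L)$. Use the coordinates $t_1$ and
$t=t_1+t_2$, and let $j$ be the embedding which adds the points $t_1=\pm\infty$.
The cone is $Z_+\oplus Z_-$, where $Z_\pm=Z_\pm(F)$ is the restriction of
$\RR j_*(F\boxtimes L)$ to $t_1=\pm\infty$. We must show that
$\pi^{-1}\RR\pi_*Z_\pm\isoto Z_\pm$. By (I), we may assume that $L$ is a sheaf. It
is then enough to see that the sheaves $H^kZ_\pm$ are constant on the fibers of
$\pi$ \cite[Proposition 2.7.8]{KS90}.

Let $B$ run through the small closed balls around $x\in M$, and let $F_B$ be the
direct image on $\R$ of $F|_{B\times\R}$. By proper base change,
\[
H^kZ_\pm(F)|_{\{x\}\times N\times\R}\simeq\varinjlim_BH^kZ_\pm(F_B).
\]
The complex $F_B$ is constructible, hence constant for $\pm t_1\gg0$. Near
$t_1=\pm\infty$, with $t$ finite, we may use $(t_2,t)$ as topological coordinates.
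In these coordinates $F_B\boxtimes L$ does not depend on $t$, and so neither does
$Z_\pm(F_B)$.
\end{proof}

Taking $N=\pt$ and $L=\C^\E$, and using \eqref{eq:stable}, we get
\begin{equation}\label{eq:dual}
\C^\E\ctens F\simeq\cihom(F^*,\omega^\E_M)\simeq\Edual(\C^\E\ctens F^*).
\end{equation}
Let $f$ be an analytic map to $M$, and $S\subset M$ a locally closed subanalytic
set. Verdier duality exchanges $f^!$ with $f^{-1}$, and $\rhom(\C_S,\ast)$ with
$\C_S\otimes\ast$. Hence the proposition also gives
\begin{equation}\label{eq:comm}
f^!F\cetens L\isoto f^!(F\cetens L),\qquad
\rhom(\C_S,F)\cetens L\isoto\rihom(\C_S,F\cetens L).
\end{equation}

\begin{corollary}\label{co:ext}
Let $K\in\E(M)$ be $\R$-constructible and $L\in\E(N)$ stable. Then the natural
morphisms
\[
K\cetens L\to\cihom(p_1^{-1}\Edual K,p_2^!L),\qquad
f^!K\cetens L\to f^!(K\cetens L)
\]
are invertible. If $N=M$, then $\delta^!(K\cetens L)\simeq\cihom(\Edual K,L)$.
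\end{corollary}

\begin{proof}
The first morphism is adjoint to
$(\Edual K\ctens K)\cetens L\to\omega^\E_M\cetens L\simeq p_2^!L$. The question
being local, let $K=\C^\E\ctens F$. Then $\Edual K\simeq\C^\E\ctens F^*$ and
$f^!K\simeq\C^\E\ctens f^!F$, by \eqref{eq:dual} and \eqref{eq:comm}. As $L$ and
$p_2^!L$ are stable, the factors $\C^\E$ can be dropped, and we are reduced to
Proposition~\ref{pr:ext} and \eqref{eq:comm}. For the last statement, apply
$\delta^!$ to the first morphism.
\end{proof}

\subsection{Testing on cubes}

\begin{lemma}\label{le:test}
Consider a family of cubes $f$ in $M$ such that every compact set is covered by
finitely many of the sets $f(Q)$.
\begin{enumerate}[\rm(i)]
\item A morphism $v$ in $\E(M\times N)$ is invertible if each $f^!v$ is invertible
over $Q$.
\item An object $K\in\E(M)$ is $\R$-constructible if, over $Q$, each $f^!K$ is an
iterated extension of objects $\C^\E\ctens F$ with $F$ constructible.
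\end{enumerate}
\end{lemma}

\begin{proof}
Let $U\subset M$ be a relatively compact subanalytic open set. By definable choice
it has a finite subanalytic stratification such that each stratum $S'$ is the
homeomorphic image, under one of the cubes $f$, of a locally closed subanalytic
set $S\subset Q$. Then $\C_{S'}\simeq\RR f_{!!}\C_S$. So, for any $K$, the object
$\rihom(\C_U,K)$ is an iterated extension of the objects
\[
\rihom(\C_{S'},K)\simeq\RR f_*\rihom(\C_S,f^!K).
\]
These depend only on $f^!K$ over $Q$. Note also that
$\C_U\otimes K\simeq\C_U\otimes\rihom(\C_U,K)$. Taking for $K$ the cone of $v$
gives (i). Since $\overline S$ is compact, \eqref{eq:comm} and the projection
formula give
\[
\RR f_*\rihom(\C_S,\C^\E\ctens F)\simeq\C^\E\ctens\RR f_*\rhom(\C_S,F).
\]
Hence (ii) follows from Lemma~\ref{le:cone}.
\end{proof}

\section{Enhanced tempered distributions}\label{se:temp}

In this section we consider the enhanced de Rham functor on real manifolds, and
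compute it for normal connections.

\subsection{The real de Rham functor}\label{ss:drT}
Let $\T_M$ be the kernel of $\partial_t-1$ acting on $\Dbt_{M\times\mathsf P}$,
over $M\times\R$. For $\M\in\sD^{\mathrm b}(\D_M)$, set
\[
\drT_M(\M)=\T_M^\vee\ltens_{\D_M}\M\,[1]\in\sD(M).
\]
For $U\subset M$ subanalytic and open, $\partial_t-1$ is bijective on
$\Dbt(U\times\R)$: its inverse is the Fourier multiplier
$(\sqrt{-1}\,\tau-1)^{-1}$ in the variable $t$. The restriction maps of $\Dbt$ are
onto. So $\partial_t-1$ is an epimorphism, $\T_M$ is quasi-isomorphic to the
corresponding two-term complex, and $\RR\pi_*\T_M=0$. Over $\{|t|<1\}$,
multiplication by $e^t$ identifies $\pi^{-1}\Dbt_M=\ker\partial_t$ with $\T_M$.
Using (I), we get
\begin{equation}\label{eq:i0}
\RR\pi_*\drT_M(\M)=0,\qquad i_0^!\drT_M(\M)\simeq(\Dbt_M)^\vee\ltens_{\D_M}\M .
\end{equation}
For $f\colon M'\to M$, applying (T) to $f\times\id_{\mathsf P}$ gives
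\begin{equation}\label{eq:pull}
\drT_{M'}(f^*\M)\isoto f^!\drT_M(\M).
\end{equation}
The function $e^t$ is a tempered distribution on an interval if and only if the
interval is bounded above. Hence $\drT_\pt(\C)=\C_{\{t<*\}}[1]$, and by
\eqref{eq:pull}
\begin{equation}\label{eq:trivial}
\drT_M(\A_M)\simeq\omega_M\otimes\C_{\{t<*\}}[1].
\end{equation}
An analytic function $g$ acts invertibly on $\T_M$ over $\{g\ne0\}$, since $1/g$ is
tempered there by \L ojasiewicz's inequality. Therefore
\begin{equation}\label{eq:loc}
\drT_M(\M)\isoto\drT_M(\M[1/g])\quad\text{over }\{g\ne0\}.
\end{equation}

Let now $X$ be a complex manifold. By (T) for the embedding
$X\times\mathsf P\to X\times\mathbb P$, the object $\OO^\E_X$ is the Dolbeault
complex of $\T_X[1]$. Taking $X\times\overline X$ as complexification of $X$, we
thus have
\begin{equation}\label{eq:complex}
\drE_X(\M)\simeq\drT_X(\M\boxtimes\OO_{\overline X})[-d_X].
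\end{equation}

\subsection{Products}\label{ss:prod}
The tensor product of distributions sends $\T_M\boxtimes\T_N$ to the common kernel
of $\partial_{t_1}-1$ and $\partial_{t_2}-1$ on $M\times N\times\R_\infty^2$. In
the coordinates $t_1$ and $t=t_1+t_2$, this is the common kernel of
$\partial_{t_1}$ and $\partial_t-1$, that is,
$\mu^{-1}\T_{M\times N}=\mu^!\T_{M\times N}[-1]$. By adjunction we get a morphism
$\T_M[1]\cetens\T_N[1]\to\T_{M\times N}[1]$, linear over $\D_M$ and $\D_N$. It
induces
\[
\kappa\colon\drT_M(\M)\cetens\drT_N(\N)\to\drT_{M\times N}(\M\boxtimes\N).
\]
For $f\colon M'\to M$, the following diagram commutes:
\begin{equation}\label{eq:square}
\vcenter{\xymatrix{
\drT(f^*\M)\cetens\drT(\N)\ar[r]^-\kappa\ar[d]
 &\drT(f^*\M\boxtimes\N)\ar[d]^\wr\\
f^!\bigl(\drT(\M)\cetens\drT(\N)\bigr)\ar[r]^-{f^!\kappa}
 &f^!\drT(\M\boxtimes\N).}}
\end{equation}
Indeed, the vertical arrows are adjoint to integration along the fibers of $f$.
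On the complexes of distributions involved, this integration commutes with the
operators $\partial_{t_i}-1$, and with the tensor product by a distribution in the
other variables.

\begin{lemma}\label{le:stable}
The object $\drT_N(\N)$ is stable, and $\kappa$ is invertible for $M=\pt$ and
$\M=\C$.
\end{lemma}

\begin{proof}
It suffices to consider $\kappa\colon\C^\E\ctens\T_N\to\T_N$. Over $\{|t_1|<1\}$,
the product $\C_{\{t_1<*\}}\boxtimes\T_N\to\mu^{-1}\T_N$ is the multiplication
$e^{t_1}\colon q_2^{-1}\T_N\to\mu^{-1}\T_N$, which is an isomorphism. Now $\iota$
factors through $\C_{\{|t_1|<1\}}[1]$, and the fundamental class of the section
$\{t_1=0\}$ of $\mu$ has trace one. Hence $\kappa\circ(\iota\ctens\T_N)$ is the
restriction of that isomorphism to $\{t_1=0\}$. So $\T_N$ is a direct summand of
the stable object $\C^\E\ctens\T_N$. It is therefore stable, and $\kappa$ is
invertible.
\end{proof}

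\subsection{The case of a normal connection}

\begin{lemma}\label{le:normal}
Let $\V$ be a free $\A[1/(z_1\cdots z_d)]$-module near $\overline Q$ with a normal
connection, and let $He^\psi$ be as in the definition. Set
$\tau_j(z,t)=(z,t+\psi_j(z))$. For $\N\in\sD^{\mathrm b}(\D_N)$ there are
isomorphisms over $Q$, compatible with $\kappa$,
\[
\drT(\V\boxtimes\N)\simeq\bigoplus_j\tau_j^{-1}\drT(\A\boxtimes\N).
\]
In particular, $\drT(\V)\simeq\bigoplus_j\C_{\{t+\psi_j<*\}}[d+1]$ over $Q$.
\end{lemma}

\begin{proof}
Over $Q$, the left hand side is obtained by tensoring with $\N$ the de Rham
complex, in the variables $z$, of the connection $d+A$ acting on $\T^{\oplus n}$.
Multiplication by $H$ is an automorphism of $\T^{\oplus n}$, and
$H^{-1}(d+A)H=d-d\psi$. The substitution $\tau_j$ preserves tempered
distributions, and sends a section $e^tv$ of $\T$ to $e^te^{\psi_j}v$. So it
carries $d$ to $d-d\psi_j$. Both operations are $\D_N$-linear and commute with the
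tensor product by distributions on $N\times\R$. Moreover, translating $t_1$ by
$\psi_j$ translates $t_1+t_2$ by $\psi_j$. This proves the first statement. The
second follows from \eqref{eq:trivial}.
\end{proof}

\section{Riemann-Hilbert correspondence}\label{se:RH}

We now prove the theorem of the introduction. It is the conjunction of
Theorems~\ref{th:constr}, \ref{th:rec} and~\ref{th:ff}.

\subsection{Constructibility}

\begin{theorem}\label{th:constr}
For $\M\in\Dhol(\D_M)$, the object $\drT_M(\M)$ is $\R$-constructible. Hence so is
$\drE_X(\M)$ for $\M\in\Dhol(\D_X)$.
\end{theorem}

\begin{proof}
Let $f$ be an adapted cube. By \eqref{eq:pull}, \eqref{eq:loc} and
Lemma~\ref{le:normal}, each cohomology object of $f^!\drT_M(\M)$ has over $Q$ the
form
\begin{equation}\label{eq:P}
P=\bigoplus_{j=1}^n\C_{\{t+\psi_j<*\}}
\simeq\C^\E\ctens\bigoplus_{j=1}^n\C_{\{t+\psi_j=0\}}[-1].
\end{equation}
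We conclude by Corollary~\ref{co:cubes}, Lemma~\ref{le:test}~(ii) and
\eqref{eq:complex}.
\end{proof}

The same description shows that endomorphisms can be tested at points. Denote by
$i_x$ the embedding of a point $x$.

\begin{lemma}\label{le:rigid}
Let $\M\in\Dhol(\D_M)$, and let $\theta$ be an endomorphism of $\drT_M(\M)$ in
$\E(M)$. If $i_x^!\theta$ is invertible for every $x\in M$, then so is $\theta$.
\end{lemma}

\begin{proof}
By \eqref{eq:i0} and \eqref{eq:pull}, we may regard $\theta$ as a morphism in
$\sD(M)$, and $i_x^!\theta$ is invertible in $\sD(\pt)$. By
Lemma~\ref{le:test}~(i), it suffices to show that $\theta$ induces an automorphism
of each object $P$ in \eqref{eq:P}.

The ind-sheaf $P$ is a subobject of $\C_{Q\times\R}^n$, and the sets
$\{t+\psi_j<c\}$ are connected. So the endomorphisms of $P$ form a subalgebra of
the algebra of constant $n\times n$ matrices. Near a point $z\in Q$ the $\psi_j$
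are bounded, so that $P=\C^n_{\{t<*\}}$ there, and
$i_z^!P[d]\simeq\C^n_{\{t<*\}}$. Thus $i_z^![d]$ commutes with taking the
cohomology of $f^!\drT_M(\M)$, and the matrix of $\theta$ on $P$ is that of
$i_{f(z)}^!\theta$ on a cohomology object. This matrix is invertible. Its inverse
is a polynomial in it, and so is again an endomorphism of $P$.
\end{proof}

\subsection{K\"unneth formula}

\begin{theorem}\label{th:kunneth}
If $\M\in\Dhol(\D_M)$ and $\N\in\sD^{\mathrm b}(\D_N)$, then $\kappa$ is an
isomorphism in $\E(M\times N)$.
\end{theorem}

\begin{proof}
By Theorem~\ref{th:constr}, Lemma~\ref{le:stable} and Corollary~\ref{co:ext}, the
left vertical arrow of \eqref{eq:square} is invertible for holonomic $\M$. So
$f^!$ carries the morphism $\kappa$ for $\M$ to the one for $f^*\M$. Taking for
$f$ the map to a point, Lemma~\ref{le:stable} gives the result for $\M=\A_M$.

In general, by Corollary~\ref{co:cubes} and Lemma~\ref{le:test}~(i), it suffices
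to treat $f^*\M$ over $Q$, for $f$ an adapted cube. By \eqref{eq:loc} and
truncation, we may replace $f^*\M$ by a normal connection.
Lemma~\ref{le:normal} reduces this case to that of $\A$.
\end{proof}

Let $X$ be a complex manifold, $\M\in\Dhol(\D_X)$ and
$\N\in\sD^{\mathrm b}(\D_X)$. Taking \eqref{eq:complex} into account,
Corollary~\ref{co:ext}, Theorem~\ref{th:kunneth} and \eqref{eq:pull} give in turn
\begin{equation}\label{eq:kernel}
\begin{split}
\cihom(\Edual\drE_X\M,\drE_X\N)
&\simeq\delta^!(\drE_X\M\cetens\drE_X\N)\\
&\simeq\delta^!\drE_{X\times X}(\M\boxtimes\N)\\
&\simeq\drE_X(\M\ltens_{\OO_X}\N)[-d_X].
\end{split}
\end{equation}
Apply $\alpha\,i_0^!\RR^\E$. By \eqref{eq:fhom}, \eqref{eq:i0} and the Dolbeault
lemma for distributions, we obtain, functorially in $\M$ and $\N$,
\begin{equation}\label{eq:main}
\fhom(\Edual\drE_X\M,\drE_X\N)[d_X]\simeq
\Omega_X\ltens_{\D_X}(\M\ltens_{\OO_X}\N).
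\end{equation}

\subsection{Reconstruction}

\begin{theorem}\label{th:rec}
There is an isomorphism $\M\simeq\fhom(\Edual\drE_X\M,\OO^\E_X)[d_X]$ in
$\sD^{\mathrm b}(\D_X)$, functorial in $\M\in\Dhol(\D_X)$.
\end{theorem}

\begin{proof}
Take $\N=\D_X\otimes_{\OO_X}\Omega_X^{\otimes-1}$, which carries two commuting left
actions of $\D_X$. We use one to form $\drE_X$. The morphisms in
\eqref{eq:kernel} are defined in the categories of modules for the other action,
and their invertibility can be checked after forgetting it. So \eqref{eq:main}
holds in $\sD^{\mathrm b}(\D_X)$. Now $\drE_X\N\simeq\OO^\E_X$, and the right hand
side of \eqref{eq:main} is
$(\Omega_X\otimes_{\OO_X}\M)\ltens_{\D_X}\N\simeq\M$.
\end{proof}

\subsection{Full faithfulness}

\begin{theorem}\label{th:ff}
The functor $\drE_X\colon\Dhol(\D_X)\to\E(X)$ is fully faithful.
\end{theorem}

\begin{proof}
Let $\mathbb D$ be the duality functor for holonomic modules. Set $\Phi=\drE_X$
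and $\Phi'=\Edual\circ\drE_X\circ\mathbb D$. All modules below are holonomic.

\smallskip\noindent(i)
One has
$\Omega_X\ltens_{\D_X}(\mathbb D\M\ltens_{\OO_X}\N)\simeq\rhom_{\D_X}(\M,\N)[d_X]$.
Hence \eqref{eq:main}, with $\mathbb D\M$ in place of $\M$, gives a bijection
\begin{equation}\label{eq:bij}
\Hom(\M,\N)\isoto\Hom(\Phi'\M,\Phi\N),
\end{equation}
natural in both variables. The images of the identities form a morphism of
functors $\eta\colon\Phi'\to\Phi$, and \eqref{eq:bij} is the map
$v\mapsto\Phi(v)\circ\eta_\M$. So $\Phi$ is faithful, on any complex manifold, and
$\eta_\M\ne0$ if $\M\ne0$. If $\eta_\M$ has a right inverse, then composition with
$\eta_\M$ is injective on $\Hom(\Phi\M,\Phi\N)$, and \eqref{eq:bij} shows that
$\Phi$ is full. It remains to find such an inverse.

\smallskip\noindent(ii)
For a closed submanifold $i\colon Z\to X$, let $\B_Z$ be the module of delta
functions along $Z$. One has $\B_Z[1/g]=0$ whenever $g$ vanishes on $Z$. So
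\eqref{eq:loc} shows that $\drE_X\B_Z$ vanishes over $X\setminus Z$. Since
$i^*\B_Z\simeq\OO_Z[d_X-d_Z]$, we get from \eqref{eq:pull} and \eqref{eq:trivial}
\begin{equation}\label{eq:delta}
\drE_X\B_Z\simeq\RR i_*i^!\drE_X\B_Z\simeq\RR i_*\C^\E[d_Z].
\end{equation}
For the diagonal $\Delta\subset X\times X$, this reads
$\drE_{X\times X}(\B_\Delta[d_X])\simeq\RR\delta_*\omega^\E_X$.

As $\B_\Delta\simeq\D_X\otimes_{\OO_X}\Omega_X^{\otimes-1}$, the definition of
$\mathbb D$ and biduality give the first isomorphism in
\begin{align*}
\Hom(\M,\N)&\simeq\Hom(\M\boxtimes\mathbb D\N,\B_\Delta[d_X])\\
&\hookrightarrow\Hom(\Phi\M\cetens\Phi\mathbb D\N,\RR\delta_*\omega^\E_X)
\simeq\Hom(\Phi\M,\Phi'\N).
\end{align*}
The injection comes from the faithful functor $\drE_{X\times X}$ and
Theorem~\ref{th:kunneth}, and the last isomorphism from adjunction. These maps are
natural in both variables. The images of the identities thus form a morphism of
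functors $\varepsilon\colon\Phi\to\Phi'$, with $\varepsilon_\M\ne0$ if $\M\ne0$.

\smallskip\noindent(iii)
We claim that $\theta=\eta\circ\varepsilon$ is an automorphism of $\Phi$. Let first
$\M=\B_{\{x\}}[k]$. By \eqref{eq:delta} and \eqref{eq:dual}, both $\Phi\M$ and
$\Phi'\M$ are isomorphic to $\RR i_{x*}\C^\E[k]$, whose endomorphism ring is $\C$.
Being nonzero, $\eta_\M$ and $\varepsilon_\M$ are invertible.

For general $\M$, the algebraic local cohomology $\M'=\RR\Gamma_{[x]}\M$ is a finite
direct sum of such objects, so $\theta_{\M'}$ is invertible. The morphism
$\M'\to\M$ becomes invertible under $i_x^*$, hence under $i_x^!\Phi$ by
\eqref{eq:pull}. By naturality, $i_x^!\theta_\M$ is invertible. This holds for all
$x$, and the claim follows from Lemma~\ref{le:rigid}.

Thus $\varepsilon_\M\circ\theta_\M^{-1}$ is a right inverse of $\eta_\M$.
\end{proof}

\end{document}
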